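# Isomonodromic deformations: Exponential tori, Density and Algebraic independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the algebraic relations among solutions of the Jimbo–Miwa–Ueno equations, for any matrix size and any number of poles, assuming that one pole has Poincaré rank at least two and non-resonant exponents. Every solution whose linear system has differential Galois group containing $SL_m$ is Zariski dense in the reduced product of Takiff co-adjoint orbits. Any number of such solutions are algebraically independent, unless two of them have the same projective monodromy data. For generic exponents this covers all solutions, and the equations are strongly minimal.

## Introduction

Gaiur, Mazzocco and Rubtsov [GMR] describe isomonodromic deformations with poles of any order as Hamiltonian flows on products of co-adjoint orbits of Takiff algebras, and reduce these flows by the gauge group. We ask whether anything is left to reduce. Can a solution be confined to a smaller algebraic subvariety, and can several solutions be tied by an algebraic relation? This is a precise form of Painlevé's question of whether the equations define new functions.

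When the reduced phase space has dimension two, one obtains the Painlevé equations, and much is known. Their invariant subvarieties were classified by Nishioka, Umemura, Watanabe and others [N1, U, UW]. Algebraic independence of distinct solutions was proved by Nishioka for Painlevé I [N2], and by Nagloo and Pillay for generic parameters [NP, Na]; see also [FN, EN]. Cantat and Loray approached irreducibility through the dynamics on monodromy data [CL]. In higher dimension, Mazzocco studied the classical solutions of the Garnier systems [Ma], and Diarra and Loray classified the algebraic solutions of the irregular Garnier systems [DL]. We know of no earlier result that gives the transcendence degree of all solutions in arbitrary matrix size.

Consider the $m\times m$ system, $m\ge2$,
$$\frac{dY}{d\lambda}=A(\lambda)Y,\qquad A(\lambda)=\sum_{p=1}^n\sum_{k=0}^{r_p}\frac{A^{(p)}_k}{(\lambda-u_p)^{k+1}}+\sum_{k=1}^{r}A_k^{(\infty)}\lambda^{k-1},\tag{0.1}$$
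with $n\ge0$. As in [JMU], we require a formal solution at $\infty$ of the form
$$(1+O(\lambda^{-1}))\,\lambda^{\Theta}e^{Q(\lambda)},\qquad \Theta=\operatorname{diag}(\theta_1,\dots,\theta_m),\tag{0.2}$$
where $Q$ is a diagonal polynomial of degree $r$ with no constant term and with distinct leading coefficients. At a finite irregular pole we require the same in the variable $(\lambda-u_p)^{-1}$, with data $\Theta_p,Q_p$, up to a constant left factor. At a simple pole the residue lies in a fixed adjoint orbit, no two of whose eigenvalues differ by a non-zero integer.

The *exponents* are the eigenvalues of these residues, of the $-\Theta_p$ and of $-\Theta$. They are fixed. The times $t=(u_p,Q_p,Q)$ form a variety $\mathbb B$, and the systems (0.1) form a variety $\mathcal P\to\mathbb B$ on which the diagonal torus $H$ acts by conjugation. The isomonodromy equations are $H$-invariant algebraic vector fields on $\mathcal P$. The principal part at $u_p$ lies in a Takiff co-adjoint orbit $\mathcal O_p$, and the reduced phase space has dimension
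$$d=\sum_{p=1}^n\dim\mathcal O_p+(r+1)m(m-1)-2(m^2-1).$$

The *transcendence degree* of a collection of solutions is that of the field generated over $\mathbb C(\mathbb B)$ by the $H$-invariant polynomials in the coefficients of each of them. This field is closed under differentiation.

We call a solution *full* if its monodromy matrices, its Stokes matrices and the diagonal tori at the irregular poles, written in one basis, generate a Zariski dense subgroup of $GL_m$. By the Ramis density theorem [PS], this holds if the differential Galois group of (0.1) contains $SL_m$ at one time.

Throughout the paper we assume
$$r\ge2,\qquad \theta_a-\theta_b\notin\mathbb Z\quad\text{for }a\neq b.\tag{0.3}$$

**Theorem 0.1.** *Every full solution has transcendence degree $d$.*

Call two solutions *equivalent* if their monodromy data agree up to the action of $H$ and up to scalar factors in the monodromy matrices at the simple poles. Equivalent solutions differ by a scalar twist and a Schlesinger transformation, so they are algebraically dependent. There is no other source of dependence.

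**Theorem 0.2.** *Any $N$ pairwise inequivalent full solutions have transcendence degree $Nd$.*

Call the exponents *generic* if, besides (0.3),

- distinct exponents at a simple pole never differ by a rational number;
- for $0<k<m$, no choice of $k$ exponents at each pole has an integer total.

**Corollary 0.3.** *For generic exponents, any $N$ solutions that are distinct modulo $H$ have transcendence degree $Nd$. Moreover the reduced equations are strongly minimal: over any differential field extension of $\mathbb C(\mathbb B)$, every solution has transcendence degree $0$ or $d$.*

**Remark 0.4.** The Airy solutions of Painlevé II show that fullness cannot be dropped from Theorem 0.1. Its rational solutions are full and have $\theta_1-\theta_2\in\mathbb Z$, so non-resonance cannot be dropped either.

**Remark 0.5.** We use all the Jimbo–Miwa–Ueno times. The times of [GMR] form a subfamily of these, which exhausts them in the case of $\mathfrak{sl}_2$.

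The proof rests on a nonlinear counterpart of the exponential torus in Ramis's theorem. We define birational actions of $\mathbb C^*$ on monodromy data, called *moves*, and prove that they preserve all algebraic relations. Along a suitable curve $t(s)$, the parameter $c$ of a move enters the Riemann–Hilbert problem through $ce^{\pm2\pi is}$. A relation for one value of $c$ then gives a slowly growing function on a half-plane that vanishes on an arithmetic progression. Such a function is zero.

The moves are irregular analogues of Goldman's twist flows [Go]. For Painlevé V, nonlinear exponential tori acting on monodromy data were studied by Klimeš and by Paul and Ramis [K, PR]. We borrow contour deformations from the nonlinear steepest descent method [DZ, FIKN], and use a determinant close to Widom's constant [CGL]. The description of Stokes data by flags and continuants is standard; see [B2, B3].

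Section 1 defines the moves, and Section 2 shows that they preserve relations. Section 3 shows that full data have dense orbits and proves Theorem 0.1. Section 4 proves Theorem 0.2, and Section 5 treats generic exponents.

Two cases are not treated here. If all Poincaré ranks are at most one, as for the Schlesinger equations, our first family of moves does not exist. For ramified singularities we expect similar moves, but their orbits remain to be studied.

## 1. Monodromy data and moves

### 1.1. Monodromy data

A direction at an irregular pole is *singular* if the leading term of some $Q_a-Q_b$ is real along it. A *marking* of $t\in\mathbb B$ consists of a non-singular direction at each irregular pole, and of disjoint paths from $\infty$ to the $u_p$ that leave and arrive in these directions. We number the poles in the counterclockwise order of the paths.

At $\infty$, let $\Gamma_j$ be the ray at angle $(j-\frac12)\pi/r$ from the chosen direction. Let $Y_j$ be the solution with asymptotics (0.2) in the closed sector between $\Gamma_j$ and $\Gamma_{j+1}$. Order the indices so that $\operatorname{Re}Q_a$ decreases with $a$ far along $\Gamma_0$. Then
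$$Y_j=Y_{j-1}S_j,\qquad S_{j+2r}=h^{-1}S_jh,\qquad h=e^{2\pi i\Theta},$$
where $S_j$ is upper unitriangular for odd $j$ and lower unitriangular for even $j$. Define $Y_j^{(p)}$, $S_j^{(p)}$ and $h_p$ likewise at the finite irregular poles.

Let $M_p$ be the monodromy of $Y_0$ around $u_p$. At a simple pole put $D_p=M_p$. At an irregular pole write $Y_0^{(p)}=Y_0C_p$, and let $D_p$ be the class of $(C_p,S^{(p)}_0,\dots,S^{(p)}_{2r_p-1})$ modulo the torus at $u_p$. In this case
$$M_p=C_pS_1^{(p)}\cdots S^{(p)}_{2r_p-1}h_p^{-1}S_0^{(p)}C_p^{-1}.$$
In both cases $D_p$ lies in a smooth $GL_m$-variety $\mathcal D_p$ of dimension $\dim\mathcal O_p$. We call $(D_1,\dots,D_n)$ the *finite data*. The monodromy data $\rho=(D_p,S_j)$ form the variety $\mathcal R$ defined by
$$S_0\,M_1\cdots M_n\,S_1\cdots S_{2r-1}=h.\tag{1.1}$$

The *type* of a marking records the order of the poles and the order of the indices at each irregular pole. Marked times of a given type form a connected set. Call $A$ *stable* if its coefficients have no common non-trivial invariant subspace. We use two known results.

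**(F1)** [JMU, Mi, Pa, B1] At a marked time, the monodromy map $\mathcal P_t\to\mathcal R$ is injective, and it is an open holomorphic embedding on the stable locus. Isomonodromic solutions are the families with constant $\rho$. If $\rho$ is attained at one marked time, we call it *realised*. It is then attained at all marked times of that type outside a proper analytic subset, and the solution is meromorphic.

**(F2)** [H] The stable locus of $\mathcal P_t$, when non-empty, is smooth and connected of dimension $d+m-1$.

Fix adjacent positions $k,k+1$. Put $E_j=E_{k,k+1}$ for odd $j$ and $E_j=E_{k+1,k}$ for even $j$. Let $x_j$ be the coefficient of $E_j$ in $S_j$, and set
$$e_j=1+x_jE_j,\qquad f_j=1+x_jx_{j+1}.$$
We add a superscript $k$ when needed. Note that $x_{j+2r}=\omega^{\pm1}x_j$, where $\omega=e^{2\pi i(\theta_k-\theta_{k+1})}\neq1$.

We need three standard changes of marking [B2].

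**(C1)** A singular direction of the pair $k,k+1$ crosses the chosen direction at $\infty$ counterclockwise. The two indices exchange places in the order, and $Y_j$ becomes $Y_je_j^{-1}$. Thus $S_j\mapsto e_{j-1}S_je_j^{-1}$ and $D_p\mapsto e_0\cdot D_p$. Every order of the indices can be reached by such crossings.

**(C2)** The direction at a finite irregular pole is turned by $\pi/r_p$. This replaces $C_p$ by $C_pS_1^{(p)}$, shifts the labels $j$, and reverses the order of the indices there.

**(C3)** The paths are changed so that $u_p$ comes first. Its datum becomes $M_1\cdots M_{p-1}\cdot D_p$, and all other data are unchanged.

### 1.2. The moves

**Stokes moves.** Fix $k$ and $j$ with $f_j\ne0$. For $c\in\mathbb C^*$ put
$$x_{j-1}'=x_{j-1}+(1-c^{-1})\frac{x_{j+1}}{f_j},\quad x_j'=cx_j,\quad x_{j+1}'=\frac{x_{j+1}}c,\quad x_{j+2}'=x_{j+2}+(1-c)\frac{x_j}{f_j}.\tag{1.2}$$
The matrix
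$$(1-x_{j+1}E_{j+1}/f_j)\,e_j\,e_{j+1}\,(1-x_jE_j/f_j)\tag{1.3}$$
is diagonal and depends only on $f_j$. Hence (1.2) preserves $e_{j-1}e_je_{j+1}e_{j+2}$. So there are matrices $\gamma_l$ in the $SL_2$ of the positions $k,k+1$ with $e_l'=\gamma_{l-1}^{-1}e_l\gamma_l$ and $\gamma_{l+2r}=h^{-1}\gamma_lh$, such that $\gamma_l=1$ unless $l\equiv j-1,j,j+1 \pmod{2r}$. In particular
$$\gamma_{j-1}=1+(1-c^{-1})\frac{x_{j+1}}{f_j}E_{j+1},\qquad\gamma_{j+1}=1+(c-1)\frac{x_j}{f_j}E_j.\tag{1.4}$$
The move replaces $Y_l$ by $Y_l\gamma_l$, that is,
$$S_l\mapsto\gamma_{l-1}^{-1}S_l\gamma_l,\qquad D_p\mapsto\gamma_0^{-1}\cdot D_p .$$
We write $X_j=X_j^k$ for its generator. The move fixes $f_j$, and
$$f_jf_{j\pm1}-1\longmapsto c^{\mp1}(f_jf_{j\pm1}-1).\tag{1.5}$$

For the other two families, fix $0<k<m$. Let $V_+$ and $V_-$ be the spans of the first $k$ and the last $m-k$ basis vectors, and let $\Pi$ be the projector onto $V_+$ along $V_-$. Let $L$ be the block diagonal group, and $N_\pm$ the upper and lower block unipotent groups. Write $g^c=c^\Pi gc^{-\Pi}$.

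**Monodromy moves.** Suppose that the leading $k\times k$ minor of $M_1$ is non-zero. There are unique $\beta_\pm\in N_\pm$ with $\beta_-M_1\beta_+\in L$. With $\beta=\beta_+^c\beta_+^{-1}$, the move is $D_1\mapsto c^\Pi\cdot D_1$ together with
$$S_0\mapsto S_0\beta_-^{-1}\beta_-^c,\qquad S_1\mapsto\beta S_1,\qquad D_p\mapsto\beta\cdot D_p\quad(p>1).\tag{1.6}$$

**Connection moves.** Suppose that $u_1$ is irregular and that the leading $k\times k$ minors of $C_1$ and $C_1^{-1}$ are non-zero. There are unique $\beta_\pm,\alpha_\pm\in N_\pm$ with
$$\beta_-C_1\alpha_+\in L,\qquad\alpha_-C_1^{-1}\beta_+\in L.$$
The move is (1.6) together with
$$C_1\mapsto C_1^c,\qquad S_0^{(1)}\mapsto S_0^{(1)}\alpha_-^{-1}\alpha_-^c,\qquad S_1^{(1)}\mapsto\alpha_+^c\alpha_+^{-1}S_1^{(1)}.\tag{1.7}$$

Each move preserves (1.1). It is an action $\rho\mapsto c\cdot\rho$ of $\mathbb C^*$ on a Zariski open subset of $\mathcal R$, and it commutes with $H$.

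## 2. Invariance of the algebraic relations

Let $\mathcal P^N$ be the fibre power of $\mathcal P$ over $\mathbb B$. A *relation* of realised data $(\rho^1,\dots,\rho^N)$ is a regular function on $\mathcal P^N$ that vanishes on the corresponding tuple of solutions and on its $H^N$-translates. By analytic continuation, this notion does not depend on the marking.

**Theorem 2.1.** *Let a move be defined at the realised data $\rho^1,\dots,\rho^N$, and suppose that $c\cdot\rho^1,\dots,c\cdot\rho^N$ are realised. Then every relation of $(\rho^l)$ is a relation of $(c\cdot\rho^l)$.*

### 2.1. Functions of slow growth

Let $\mathbb H$ be a half-plane $\operatorname{Re}s>s_*$ with $s_*$ large. Call a holomorphic function on $\mathbb H$ *slow* if it is bounded by $\exp O(\log^2|s|)$. We use the following case of Carlson's theorem: a slow function that vanishes at $s_1+l$ for all large integers $l$ is zero. Indeed, its product with $e^{-\sqrt s}$ is bounded, and these zeros violate the Blaschke condition.

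Take one or two points $w\in\mathbb C$, one of them $0$, with coordinates $z_w=s^{\epsilon_w}(\lambda-w)$, $\epsilon_w>0$. Suppose we are given multivalued invertible matrices $\Psi_w$ on the discs $|z_w|<2$, and $\Psi_\infty$ outside the discs $|z_w|\le\frac12$, all holomorphic in $s$. They may have isolated singularities away from the annuli $\frac12<|z_w|<2$. Put $J_w=\Psi_\infty\Psi_w^{-1}$.

Call $s$ *regular* if $R_\infty J_w=R_w$ for some holomorphic invertible matrices $R_\infty,R_w$ on these domains, with $R_\infty(\infty)=1$. In that case put $Y=R_\infty\Psi_\infty=R_w\Psi_w$ and $A=Y'Y^{-1}$.

**Lemma 2.2.** *Suppose that $J_w^{\pm1}$ and $\Psi_w'\Psi_w^{-1}$ are single valued on the annuli and bounded there by a power of $|s|$. Let $s_0$ be regular, and fix finitely many values of $z_0$ of modulus $\frac54$. Then there is a slow function $\Delta$ with $\Delta(s_0)\neq0$ such that:*

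1. *every $s$ with $\Delta(s)\ne0$ is regular;*
2. *the entries of $\Delta A$ at the fixed values of $z_0$ extend to slow functions.*

*Proof.* Seek $R_\infty=1+\sum_w\varphi_w(z_w)$, with $\varphi_w$ in the Hardy space spanned by the negative powers on $|z_w|=1$. We need the negative part of $R_\infty J_w$ to vanish on each circle. This is an equation $\mathsf T(s)\varphi=\psi(s)$ on a fixed Hilbert space, with polynomially bounded holomorphic coefficients.

The operator $\mathsf T$ is the sum of the Toeplitz operator $\mathsf T_J$ and of terms coupling the two circles. By analyticity in the annuli, both the coupling terms and $1-\mathsf T_{J^{-1}}\mathsf T_J$ send $z_w^{-l}$ to a vector of norm at most $|s|^{O(1)}(2/3)^l$.

Since $s_0$ is regular, $\mathsf T(s_0)$ is invertible. So $\mathsf T$ and $\mathsf T_{J^{-1}}$ have index zero. Choose a constant operator $\mathsf F$ of finite rank such that $\mathsf T_{J^{-1}}(s_0)+\mathsf F$ is invertible, and write
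$$(\mathsf T_{J^{-1}}+\mathsf F)\,\mathsf T=1-\mathsf K .$$
The singular values of $\mathsf K$ satisfy $\sigma_l\le|s|^{O(1)}e^{-\epsilon l}$ for some $\epsilon>0$. Both $\tau=\det(1-\mathsf K)$ and $\tau\,(1-\mathsf K)^{-1}$ are holomorphic, and they are bounded by
$$\prod_l(1+\sigma_l)\le\exp O(\log^2|s|);$$
see [GK, Ch. V]. Moreover $\tau(s_0)\ne0$.

If $\tau(s)\neq0$, the equation is solvable. The total number of zeros of the determinants of $R_\infty$ and the $R_w$ is the total winding number of the $\det J_w$. This number is independent of $s$ and vanishes at $s_0$, so $s$ is regular.

Finally, $\tau R_0$ and $\tau R_0'$ are slow at the fixed values of $z_0$, and
$$A=R_0'R_0^{-1}+R_0\Psi_0'\Psi_0^{-1}R_0^{-1}.$$
Take for $\Delta$ the product of $\tau$ and the values of $\det(\tau R_0)$ at these points. ∎

### 2.2. Splitting the Riemann–Hilbert problem

Monodromy data define a Riemann–Hilbert problem with constant jumps. We redraw its contour with two vertices $0$ and $v$, so that the move acts at $v$ only.

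For a Stokes move we may assume $j=0$, by turning the direction at $\infty$. In this case we put $\Pi=E_{kk}$ and replace $c$ by $c^{-1}$. Define
$$q(\lambda)=\begin{cases}\lambda^{r-1}\big(\lambda-\frac r{r-1}v\big)&\text{for a Stokes move},\\[2pt] \lambda^r&\text{for a monodromy move},\\[2pt] \lambda^{r+r_1}(\lambda-u_1)^{-r_1},\quad u_1=\frac r{r+r_1}v,&\text{for a connection move}.\end{cases}$$
Take $\arg v=\pi/2r$, and choose $|v|$ so that $q(v)=\pm2\pi i$.

The derivative $q'$ has no zeros other than $0$ and $v$. Hence the graph $\operatorname{Re}q=0$ cuts the sphere into *faces*, each mapped conformally by $q$ onto the left or the right half-plane. There is one face for each ray $\Gamma_j$ at each pole of $q$. The vertices $0$ and $v$ are joined by one edge in the first two cases, and by two edges enclosing $u_1$ in the third.

From each vertex draw a curve through each adjacent face to the pole. The curves from $v$ carry the following jumps, in counterclockwise order.

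- For a Stokes move: the four factors of (1.3), in the faces of $\Gamma_{-1},\Gamma_0,\Gamma_1,\Gamma_2$.
- For a monodromy move: $\beta_-,\beta_+$, in the faces of $\Gamma_0,\Gamma_1$. The pole $u_1$ is placed near $v$, between these curves.
- For a connection move: $\beta_-,\beta_+,\alpha_-,\alpha_+$, in the faces of $\Gamma_0,\Gamma_1$ at $\infty$ and of $\Gamma_0,\Gamma_1$ at $u_1$.

The edges between $0$ and $v$ carry the diagonal matrix (1.3), or the elements of $L$ appearing in Section 1.2. The remaining factors of the Stokes matrices issue from $0$, and the remaining poles are placed near $0$. The formulae of Section 1.2 say precisely that *the move conjugates the data at $v$ by $c^\Pi$ and changes nothing else.*

Let $\nu_w$ be the order of vanishing of $q-q(w)$ at $w\in\{0,v\}$. For a small fixed $\delta>0$ put
$$\xi_w=s^{1/\nu_w}(\lambda-w),\qquad z_w=s^{-\delta}\xi_w.$$
There are constants $b_w\ne0$ such that
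$$s\,(q-q(w))=b_w\xi_w^{\nu_w}+o(1)\qquad\text{for }|z_w|\le2 .\tag{2.1}$$

We now define times $t(s)$. At each pole of $q$, the polynomial $Q$ is a fixed polynomial $Q^0$ plus the polar part of $sq\Pi$. For a Stokes move we also add $T\xi_0^r$, where $T$ is a real diagonal matrix whose entries decrease strictly except that $T_k=T_{k+1}$. Every other pole has a fixed position and a fixed polynomial $Q_p$ in the coordinate $\xi_w$ of its vertex.

These fixed quantities, together with a translation of $\lambda$, are the *parameters*. We take them in a small ball, chosen so that $t(s)$ has a marking of the given type when $\operatorname{Im}s$ is bounded and $\operatorname{Re}s$ is large. For fixed $s$, the map from the parameters to $t(s)\in\mathbb B$ is a submersion. Finally, put
$$\rho(s)=\big(ce^{-sq(v)}\big)\cdot\rho .$$

### 2.3. Local frames

**Proposition 2.3.** *For $s_*$ large, there are matrices $\Psi_\infty,\Psi_w$ satisfying the bounds of Lemma 2.2 on all of $\mathbb H$, with the following property. When $\operatorname{Im}s$ is bounded and $\operatorname{Re}s$ is large, they have the jumps and the singularities prescribed by $\rho(s)$ at the time $t(s)$, up to a constant diagonal left factor at $\infty$.*

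Thus such an $s$ is regular exactly when $\rho(s)$ is attained at $t(s)$. In that case $A$ is the corresponding system, up to the action of $H$.

*Proof.* We use two standard constructions.

First, let $Y$ be a multivalued invertible matrix. A *tail* is a curve running to an irregular pole, together with a branch of $Y$ and a constant unipotent matrix $U$. Suppose that the tails are disjoint, and that $YUY^{-1}-1$ is small near each tail and decays rapidly at the pole. Then the problem
$$G_+=G_-\,YUY^{-1},\qquad G(\infty)=1,$$
is solved by a Neumann series, and $G-1$ is small away from the initial points of the tails. The matrix $GY$ has the jumps $U$. We say that it is obtained by *attaching* the tails. Deforming the tails with fixed initial points changes $GY$ only by analytic continuation.

Second, jump data and local singularities define a holomorphic vector bundle on the sphere. Such a bundle has a frame that is regular off any given point and meromorphic there. So a Riemann–Hilbert problem is always solvable if we allow a meromorphic factor at one point.

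*Monodromy and connection moves.* Keep only the block diagonal parts of the jumps, and shrink the clusters of poles to $0$ and $v$. The second construction gives an $L$-valued solution $Y^L$, independent of $s$. It has the polynomials $Q^0$ and the prescribed exponents at the poles of $q$. Near a vertex $w$ it equals $(\lambda-w)^{\Lambda_w}$ times a meromorphic left factor, with $\Lambda_w$ block diagonal. Put
$$Y^{\rm out}=Y^Le^{sq\Pi}.$$

We attach the remaining jumps, which lie in $N_\pm$, as tails. A tail from $w$ starts at a fixed point of the circle $|z_w|=\frac14$ where $b_wz_w^{\nu_w}$ is real. It follows the lift under $q$ of a half-line of direction $\pm e^{-i\arg(s)/2}$. These tails stay in their faces, are disjoint, and avoid the other vertex. Along them
$$|\arg(\pm s(q-q(w)))|\le\pi/4,\qquad|s(q-q(w))|\ge\text{const}\cdot|s|^{\delta}.$$

By the definition of $\rho(s)$, the factor $e^{sq(v)}$ cancels in the tails from $v$. So on every tail the off-diagonal block of the jump is damped by $e^{\mp s(q-q(w))}$. This dominates the growth of any fixed branch of $Y^L$. The attached matrix $\Psi_\infty=GY^{\rm out}$ therefore has $G-1$ smaller than every power of $|s|^{-1}$. It is holomorphic in $s$, because the initial points are, and the rest of the contour may be kept locally constant.

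At each vertex, attach the same tails to $\xi^{\Lambda_w}e^{b_w\xi^{\nu_w}\Pi}$, using the data $\rho$ and starting at a large fixed radius. Insert the poles belonging to $w$. The second construction gives a solution $Y^{\rm mod}_w(\xi)$ on the $\xi$-plane, independent of $s$. It differs from $\xi^{\Lambda_w}e^{b_w\xi^{\nu_w}\Pi}$ by a left factor that grows polynomially together with its inverse. This bound is uniform when the tails move in closed subsectors of their sectors of decay. Put
$$\Psi_0=Y_0^{\rm mod}(\xi_0),\qquad\Psi_v=Y_v^{\rm mod}(\xi_v)\,\big(ce^{-sq(v)}\big)^{-\Pi}.\tag{2.2}$$
On each annulus, $\Psi_w$ and $\Psi_\infty$ have the same jumps, so $J_w$ is single valued. By (2.1) the exponential factors cancel up to a bounded factor, so $J_w^{\pm1}$ is polynomially bounded. So is $\Psi_w'\Psi_w^{-1}$, because the model solves a fixed system that is rational in $\xi$.

*Stokes moves.* Define $g_l$ by $g_2=1$ and $g_l=g_{l-1}e_l$, and put $\hat S_l=g_{l-1}S_lg_l^{-1}$. These matrices are unitriangular and have trivial $2\times2$ block in the positions $k,k+1$. The move changes neither them nor the finite data referred to $Y_2$. We attach first the $e_l$, and then the $\hat S_l$.

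Let $e^{2\pi i\Lambda}$ be the matrix (1.3), where the diagonal matrix $\Lambda$ is traceless, is supported in the positions $k,k+1$, and has real part at most $\frac12$ in modulus. Take
$$Y^{\rm out}=\lambda^\Theta(1-v/\lambda)^{\Lambda}e^{Q^0+sq\Pi},$$
and attach the factors of the $e_l$ as above.

The model problem at $v$ is now the classical one solved by parabolic cylinder functions [DZ, FIKN], and
$$Y_v^{\rm mod}=(1+O(\xi^{-1}))\,\xi^\Lambda e^{b_v\xi^2\Pi}.$$
With $\Psi_v$ as in (2.2), we get
$$J_v=B(s)(1+o(1)),\qquad B(s)=v^{\Theta-\Lambda}s^{-\Lambda/2}e^{Q^0(v)}c^\Pi .$$
So $B^{-1}J_v$ factorises by a Neumann series. After multiplication on the left by $(1+o(1))B^{-1}$, the outer solution extends over the disc about $v$. Call the result $\tilde Y$. It commutes with $T$. On any fixed branch, $\tilde Y^{\pm1}$ is bounded by
$$|s|^{O(1)}\exp O\big(|s||\lambda|^{r-1}+|s||\lambda|^r\big)=\exp o(|\xi_0|^r)\qquad\text{for }|z_0|\ge\tfrac3{10}.$$
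Here the jumps from $v$, of size $e^{O(|s|)}$, are met only where $|\lambda|$ is bounded below.

Now attach the $\hat S_l$ to $\tilde Ye^{T\xi_0^r}$, along the half-lines
$$\xi_0\in e^{i\pi l/r}\big(\tfrac13s^\delta+\mathbb R_+\big).$$
On them the jumps are damped by $\exp(-\text{const}\cdot|\xi_0|^r)$, which dominates the last bound. This gives $\Psi_\infty$.

The model at $0$ is built from $\xi^{\Theta-\Lambda}e^{b_0\xi^{r-1}\Pi+T\xi^r}$ in the same two steps. The bounds on $J_0$ follow from (2.1) as before. In this case Lemma 2.2 is used with the single point $w=0$. ∎

### 2.4. Proof of Theorem 2.1

Let $\phi$ be a relation of $(\rho^l)$. After clearing denominators, it is polynomial in the times. Fix the parameters, and let $s_0\in\mathbb H$ be a large integer, so that $\rho^l(s_0)=c\cdot\rho^l$. Suppose that all these data are attained at $t(s_0)$.

Apply Proposition 2.3 and Lemma 2.2 to each $\rho^l$. The matrix $A^l(\lambda)\prod_p(\lambda-u_p)^{r_p+1}$ is a polynomial of bounded degree, so Lagrange interpolation recovers its coefficients from finitely many values on $|z_0|=\frac54$. Substituting these expressions in $\phi$ gives a quotient $\Delta_1/\Delta_2$ of slow functions. Here $\Delta_2(s_0)\neq0$, and $\Delta_2(s)\ne0$ implies that $s$ is regular for every $l$.

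On the arithmetic progression $e^{sq(v)}=c$ we have $\rho^l(s)=\rho^l$. So $\Delta_1\Delta_2$ vanishes at all its points with large real part, and hence identically. Therefore $\phi$ vanishes at the time $t(s_0)$ on the solutions with data $c\cdot\rho^l$.

This holds for every value of the parameters and all sufficiently large integers $s_0$ at which the data are attained. By Baire's theorem, one $s_0$ serves for an open set of parameters. By (F1), $\phi$ then vanishes on these solutions over an open set of times, and so everywhere. The same applies to the $H^N$-translates of $\phi$. ∎

## 3. Density of the full solutions

### 3.1. The orbit closure

Let $\rho$ be the data of a full solution. Apply to $\rho$ a finite sequence of moves, in arbitrary markings and with independent parameters, followed by an element of $H$. The Zariski closure of the resulting set is irreducible and contains $\rho$. Let $W$ be such a closure of maximal dimension. Then:

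- $W$ is invariant under $H$ and under every move that is defined somewhere on $W$;
- every relation of $\rho$ is a relation of all data in some non-empty Euclidean open subset of $W$, which may be taken arbitrarily close to $\rho$.

The first statement follows from maximality. For the second, choose the parameters successively, generic and close to $1$. The data remain realised by (F1), so Theorem 2.1 applies at each step.

**Lemma 3.1.** *In every marking, no $f_j^k$ vanishes identically on $W$.*

*Proof.* If $f_j\not\equiv0$, then (1.5) shows that $f_{j+1}\not\equiv0$. Since $f_{j+2r}=f_j$, either none of the $f_j$ vanishes identically or all of them do. In the second case $x_jx_{j+1}=-1$ for all $j$, so $x_{j+2}=x_j\neq0$. This forces $\omega=1$, contrary to (0.3). ∎

Thus $W$ is invariant under all Stokes moves.

### 3.2. The Stokes group

Let $W'$ be the closure of the projection of $W$ to the finite data. Put $U_{ab}=1+\mathbb CE_{ab}$.

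**Lemma 3.2.** *There is an algebra $\mathcal A$ spanned by matrix units, containing the diagonal matrices and independent of the marking, whose group of units $P$ has the following properties.*

1. *In any marking, $x_j\not\equiv0$ on $W$ if and only if $E_j\in\mathcal A$.*
2. *All $S_j$ lie in $P$ on $W$.*
3. *$W'$ is $P$-invariant and is unchanged by (C1).*

*Proof.* Let $\Sigma_j$ be the closure of the set of values of $S_j$ on $W$. It is $H$-invariant, so it contains $1$. Let $\Phi$ be the set of pairs $(a,b)$ such that $U_{ab}\subset\Sigma_j$ for some $j$.

Suppose $x_j\not\equiv0$. By (1.4), suitable Stokes moves multiply $S_{j+2}$ on the left, and $S_{j-2}$ on the right, by a general element of $1+\mathbb CE_j$. Hence $x_l\not\equiv0$ for all $l\equiv j \pmod 2$, and each such $\Sigma_l$ is invariant under this group on both sides. So an adjacent pair lies in $\Phi$ exactly when the corresponding $x_j$ are not identically zero.

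Consider a crossing (C1). By the invariance just proved, the closure of the values of $S_je_j^{-1}$ is $\Sigma_j\cap\{x_j=0\}$. It has the same description in the new marking, since $S_je_j^{-1}=e_{j-1}^{-1}S_j^{\rm new}$. For the exchanged pair, the labels $j$ merely shift. Thus $\Phi$ does not depend on the marking.

Let $(a,b),(b,a')\in\Phi$ with $a\ne a'$. In a marking where $a,b,a'$ are consecutive, $\Sigma_1$ is invariant under $U_{ab}$ and $U_{ba'}$, so it contains $U_{aa'}$. Thus the diagonal matrices and the $E_{ab}$ with $(a,b)\in\Phi$ span an algebra $\mathcal A$, and (1) holds.

Turning the direction at $\infty$ by $\pi/r$ at a general time writes $S_j$ as a product of matrices $e_j$ of successive markings. This gives (2).

If an adjacent pair $(a,b)$ lies in $\Phi$, then (1.4) with $j=\pm1$ makes $\gamma_0$ a general element of $U_{ab}$. So $W'$ is $U_{ab}$-invariant, both before and after exchanging $a$ and $b$. Hence (C1) does not change $W'$. Every pair is adjacent in some marking, which gives (3). ∎

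**Lemma 3.3.** *$P=GL_m$.*

*Proof.* We show that the group in the definition of fullness normalises $P$. Then $P$ is a normal subgroup of $GL_m$ containing $H$, which proves the lemma. By Lemma 3.2(2), (C3) and induction on $p$, it suffices to treat the first pole. If a monodromy or connection move is defined on $W$, then (1.6) and Lemma 3.2(2) give
$$\beta_\pm\in P.\tag{3.1}$$

*Suppose that $u_1$ is irregular.* Expand $\det C_1$ along the first $k$ columns. For some set of $k$ rows, both the minor and its complementary minor are not identically zero on $W'$. Bring these rows to the front by (C1). The connection move is then defined, and
$$C_1V_+=\beta_-^{-1}V_+,\qquad C_1V_-=\beta_+V_- .$$
Hence $C_1\Pi C_1^{-1}=B\Pi B^{-1}$, where $B=\beta_-^{-1}\Pi+\beta_+(1-\Pi)$ lies in $P$. As $k$ is arbitrary, $C_1HC_1^{-1}\subset P$. By (C2) the same holds in every sector at $u_1$. A unitriangular matrix satisfies $S=\sum_aSE_{aa}S^{-1}E_{aa}$. So all the $C_1S_j^{(1)}C_1^{-1}$ lie in $P$, and so does $M_1$.

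*Suppose that $u_1$ is simple.* Let $\mathcal G$ be the closure of the values of $M_1$. It is irreducible and stable under conjugation by $P$. Let $\mathbf e_a$ be the basis vectors, and put $V_a=\mathcal A\mathbf e_a$. Let $V_a^\circ\subset V_a$ be the subspace annihilated by $\mathbf e_a^*\mathcal A$. It is spanned by the $\mathbf e_b\in V_a$ with $V_b\ne V_a$.

Call $a$ *periodic* if it belongs to a cyclic sequence $(a_l)$ such that
$$gV_{a_l}=V_{a_{l+1}},\qquad gV^\circ_{a_l}=V^\circ_{a_{l+1}}\qquad\text{for all }g\in\mathcal G.$$
The algebra $\mathcal A$ consists of the matrices preserving all the $V_a$. So it suffices to show that every index is periodic.

Draw an arrow $a\to b$ if $g_{ba}\not\equiv0$ on $\mathcal G$, allowing loops. Consider a cycle $(a_l)$ with no other arrows among its vertices. The principal submatrix of a general $g\in\mathcal G$ on these vertices is monomial and invertible. Bring them to the front by (C1). Since $\beta_-g\beta_+\in L$, the inclusion (3.1) gives
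$$g\,\mathbf e_{a_l}\in\mathcal A\mathbf e_{a_{l+1}},\qquad\mathbf e^*_{a_{l+1}}g\in\mathbf e^*_{a_l}\mathcal A .$$
The same holds for all $P$-conjugates of $g$. So $g$ maps $V_{a_l}$ into $V_{a_{l+1}}$ and $V^\circ_{a_l}$ into $V^\circ_{a_{l+1}}$. These inclusions are equalities because the sequence is cyclic. The vertices of such a cycle are therefore periodic.

Next, let $(b_l)$ be any cycle starting at a periodic index $b_0=a_0$. Then $\mathbf e_{b_l}\in V_{a_l}$ for all $l$. If $\mathbf e_{b_l}\in V^\circ_{a_l}$ for one $l$, the same holds for all later $l$. On returning to $a_0$ we would get $\dim V_{a_0}<\dim V_{a_l}=\dim V_{a_0}$. Hence $V_{b_l}=V_{a_l}$, and all the $b_l$ are periodic.

Every index lies on a cycle, since $\det g\ne0$. If some index were not periodic, there would be a cycle of non-periodic indices. A shortest such cycle has no other arrows among its vertices, which is a contradiction. ∎

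### 3.3. Moving the flags

**Proposition 3.4.** *Let $\mathcal W\subset\mathcal R^N$ be a connected $H^N$-invariant complex submanifold on which no $x_j^k$ or $f_j^k$ of any factor vanishes. Assume that:*

1. *the fields $X_j^k$, acting on each factor separately, are tangent to $\mathcal W$;*
2. *the generators of the other moves, in all markings and acting on all factors at once, are tangent to $\mathcal W$ where they are defined.*

*Then the projection of $\mathcal W$ to the finite data is generically a submersion, and $\dim\mathcal W\ge N(d+m-1)$.*

*Proof.* We first undo the choice of basis in each factor. Given $\rho$ and $g_0\in GL_m$, put $g_j=g_{j-1}S_j$. Let $F_j$ be the flag spanned by the columns of $g_j$, taken in their order for odd $j$ and in reverse order for even $j$. The map
$$(\rho,g_0)\mapsto(g_0\cdot D_1,\dots,g_0\cdot D_n;\ F_0,\dots,F_{2r-1})$$
has the $H$-orbits as its fibres. The other flags are obtained from these by the total monodromy. Let $\widetilde{\mathcal W}$ be the image of $\mathcal W\times GL_m^N$. It has dimension $\dim\mathcal W+N(m^2-m)$.

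A Stokes move lifts to the map $g_l\mapsto g_l\gamma_l$, which fixes the finite data and moves only $F_j$ and $F_{j+1}$. By (1.4),
$$X_j^k=\frac{f_j^k-1}{f_j^k}\,(\eta_j^k+\eta_{j+1}^k).\tag{3.2}$$
Here $\eta_j^k$ moves one subspace of $F_j$ in its pencil, with the velocity induced by $\dot g_j=g_jE_{j+1}/x_j$.

Work in one factor, with everything but its flags fixed. Let $\mathcal T$ be the sheaf of vector fields tangent to $\widetilde{\mathcal W}$. Let $\mathcal L_j$ be the span of the $\eta_j^k$ over $k$, and put $\mathcal L=\sum_j\mathcal L_j$. By (3.2), all the $\mathcal L_j$ are congruent modulo $\mathcal T$. Each $\mathcal L_j$ comes from a distribution on the $j$-th flag variety. That distribution is bracket generating, because the simple root vectors generate the nilpotent subalgebra.

We claim that every iterated bracket $\zeta$ of sections of this distribution lies in $\mathcal T+\mathcal L$. Assume this for $\zeta$, and let $\eta$ be another section. Choose $\zeta'\in\mathcal L_{j+1}$ and $\eta'\in\mathcal L_{j+2}$ such that $\zeta+\zeta'$ and $\eta+\eta'$ lie in $\mathcal T$. Their bracket lies in $\mathcal T$. Since $F_j,F_{j+1},F_{j+2}$ lie in three different flag varieties, it differs from $[\zeta,\eta]$ by a section of $\mathcal L$. This proves the claim.

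Hence $\mathcal T+\mathcal L_2$ contains all motions of the flags. So the fibres of $\widetilde{\mathcal W}$ over the finite data have codimension at most $N(m-1)$ in the product of the flag varieties. Within a fibre, the flags $F_0,F_1$ of all factors move freely and independently. In particular, the other moves are defined at a general point.

We lift a monodromy or connection move by $g_0\mapsto g_0\beta^{-1}$, so that it fixes the data at $u_2,\dots,u_n$. In each factor its velocity in $\mathcal D_1$ depends only on the datum at $u_1$ and on $F_0,F_1$. Varying these flags in one factor and subtracting velocities gives vectors tangent to the projection of $\widetilde{\mathcal W}$ and supported in that factor.

For a monodromy move with $k=1$, the velocity is the action of the projector $\beta_+\Pi\beta_+^{-1}$. Its image is the line of $F_1$, and its kernel is $M_1^{-1}$ applied to the hyperplane of $F_0$. Such projectors fill an open set of the projectors of rank one, so their differences span $\mathfrak{sl}_m$. We obtain all directions along the $GL_m$-orbit of $D_1$.

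For a connection move, the matrices $\alpha_-$ and $\alpha_+$ are determined by $F_1$ and $F_0$ respectively, and they fill independent open subsets of $N_\mp$. By (1.7), using all $k$, we obtain all variations of $S_1^{(1)}$. By (C2) the same holds for every $S_j^{(1)}$.

So we obtain the whole tangent space of $\mathcal D_1$, and by (C3) that of every $\mathcal D_p$. Therefore
$$\dim\mathcal W\ge N\Big(\sum_p\dim\mathcal D_p+rm(m-1)-(m-1)-(m^2-m)\Big)=N(d+m-1).\qquad∎$$

*Proof of Theorem 0.1.* By Lemmas 3.1–3.3, Proposition 3.4 applies with $N=1$ to a dense open subset of $W$. So $\dim W\ge d+m-1$. By (F1), every relation of $\rho$ vanishes on a non-empty open subset of the stable locus of $\mathcal P$. By (F2) it vanishes on the whole stable locus. ∎

## 4. Algebraic independence

We may assume $d>0$. By (F1) and (F2), the data of all full solutions lie on one irreducible component $\mathcal R_0$ of $\mathcal R$. This is the variety $W$ of Section 3. In particular, no entry of $S_j$ allowed by triangularity vanishes identically on $\mathcal R_0$, and $\mathcal R_0$ dominates the finite data.

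### 4.1. The Stokes moves of one simple root

Fix $k$, and put
$$w_j=f_jf_{j+1},\qquad Z_j=X_j+X_{j+1},\qquad K_j=f_jf_{j+2}+x_jx_{j+3}.$$

**Lemma 4.1.** *The following hold on $\mathcal R_0$.*

1. *If $k'=k\pm1$, the functions $f_j^{k'}$ are not all annihilated by the fields $X_l^k$.*
2. *$w_j\not\equiv1$.*
3. *If $r\ge3$ and $K_j$ is annihilated by all the $X_l$, then $K_j$ is a constant and $K_j^2=\omega^{\pm1}$.*
4. *$Z_jw_{j+1}\not\equiv0$.*
5. *Each $X_l$ is a combination, with rational coefficients, of the $Z_j$ and the generators of $H$.*
6. *For every $l\ge0$, the field $w_j^{-l}Z_j$ lies in the complex Lie algebra generated by $X_j$ and $X_{j+1}$.*

*Proof.* (1) Let $l$ be odd, and write $\gamma_{l-1}=1+\varepsilon E_{k+1,k}$ for the move generated by $X_l$. This move fixes $x_{l-1}^{k+1}$ and acts by
$$(S_l)_{k+1,b}\mapsto(S_l)_{k+1,b}-\varepsilon\,(S_l)_{k,b}\qquad(b>k+1).\tag{4.1}$$
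So it changes $f_{l-1}^{k+1}$. The case $k'=k-1$ follows on shifting $j$ by one and reversing the order of the indices.

For (2) and (3), define vectors $y_j\in\mathbb C^2$ by $y_{j+1}=y_{j-1}+x_jy_j$, with $y_1,y_0$ the standard basis. Dividing $\det(y_{j-1},y_{j+l})$ by $\det(y_{j-1},y_j)=\pm1$ gives
$$x_j,\quad f_j,\quad (w_j-1)/x_{j+1},\quad K_j\qquad\text{for }l=1,2,3,4.$$
Let $\mu$ be the $2\times2$ block of $e_1\cdots e_{2r}h^{-1}$. Then $y_{j+2r}=h_j\mu y_j$, where $h_j$ is alternately $e^{2\pi i\theta_k}$ and $e^{2\pi i\theta_{k+1}}$. Up to a common change of basis, the move $X_j$ fixes $\mu$ and changes only $y_j$, $y_{j+1}$ and their translates. By (3.2), any $2r-1$ consecutive lines $\mathbb Cy_j$ can be moved independently.

(2) For $r\ge3$, the lines of $y_{j-1}$ and $y_{j+3}$ are independent. For $r=2$, the identity $w_j\equiv1$ would make $\mu$ scalar, and then all the $f_l$ would be constant. If $m\ge3$, this contradicts (1). If $m=2$, it makes $M_1\cdots M_n$ constant on the finite data, so that $d=0$.

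(3) For $r\ge4$, the function $K_j$ is a non-constant function of six independent lines. For $r=3$,
$$K_j=h_j\,\frac{\det(y_{j-1},\mu y_{j-2})}{\det(y_{j-1},y_{j-2})}.$$
This is independent of the two lines only if $\mu$ is scalar. Then $K_j^2=h_j^2\det\mu=\omega^{\pm1}$.

(4) Take $j=0$ and suppose $Z_0w_1\equiv0$. By (1.5), the move $X_0$ then multiplies $w_1-1$ by $c$. As $c\to0$ we have $f_1\to\infty$ by (2), so $f_2\to0$. But for $r=2$ we have $f_2\to\infty$. For $r\ge3$ we have $f_2\to K_0/f_0$, which is not identically zero by (3).

(5) By (3.2), the field $\sum_{j=1}^{2r}(-1)^j\frac{f_j}{f_j-1}X_j$ moves no flag, so it is tangent to the $H$-orbits. Modulo the $Z_j$ it equals $\sigma X_0$, where
$$\sigma=\sum_{j=1}^{2r}\frac{f_j}{f_j-1}=2r+\sum_{j=1}^{2r}\frac1{x_jx_{j+1}} .$$
So it suffices to show that $\sigma\not\equiv0$. Follow a general orbit of $X_0$. For $r=2$, as $c\to\infty$ we have $f_1\to1/f_0$ and $f_2,f_3\to\infty$, so $\sigma\to3$.

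For $r\ge3$, by (2) the function $x_2$ has a simple zero on the orbit. There $\sigma$ has a pole, unless $x_1+x_3=0$ or $x_{-1}=0$. At that point
$$K_0=1+x_0(x_1+x_3),\qquad K_{-1}=1+x_{-1}x_0 ,$$
and both functions are constant on the orbit. So $\sigma\equiv0$ would give $K_0\equiv1$ or $K_{-1}\equiv1$, contradicting (3).

(6) Differentiating (1.2) gives $[X_{j+1},X_j]=w_j^{-1}Z_j$. It is enough to check this on $x_{j-1},\dots,x_{j+3}$, since the changes of these entries determine the $\gamma_l$. By (1.5), $X_{j+1}w_j=w_j-1$. Hence
$$[X_{j+1},w_j^{-l}Z_j]=\big((l+1)w_j^{-l-1}-l\,w_j^{-l}\big)Z_j,$$
and induction on $l$ finishes the proof. ∎

### 4.2. Invariant correspondences

Call a connected $H^N$-invariant complex submanifold $\mathcal W\subset\mathcal R_0^N$ *admissible* if it submerses onto an open subset of each factor, and if the generators of all moves, acting on all factors at once, are tangent to it. We shrink $\mathcal W$ to a neighbourhood of a general $H^N$-orbit when convenient.

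Parts (5) and (6) of Lemma 4.1, with Lagrange interpolation in $w_j^{-1}$, give the following separation principle.

**(S)** *Suppose that the function $w_j^k$ of one factor differs on $\mathcal W$ from that of every other factor. Then $Z_j^k$, acting on that factor alone, is tangent to $\mathcal W$. If this holds for all $j$, the same is true of all the $X_j^k$.*

For $N=2$, say that a function *agrees* if it takes equal values at $\rho$ and $\rho'$ for all $(\rho,\rho')\in\mathcal W$. A tangent field acting on one factor alone annihilates every function that agrees.

**Lemma 4.2.** *Let $\mathcal W\subset\mathcal R_0^2$ be admissible. If one function $w_j^k$ agrees, then $\rho$ and $\rho'$ are equivalent on $\mathcal W$.*

*Proof.* By (S) and Lemma 4.1(4), if $w_{j+1}$ agrees then so does $w_j$. So all the $w_j$ agree for this $k$. Denoting values at $\rho'$ by primes, we get
$$f_j'=\kappa^{(-1)^j}f_j$$
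for a function $\kappa$ on $\mathcal W$. Since $X_jf_j=0$, this function is annihilated by every $X_j$. We first show that $\kappa=1$. Suppose not.

*The case $r\ge3$.* Follow the identity $f_2'=\kappa f_2$ along $X_0$ and let $c\to0$. This gives $K_0'=\kappa^2K_0$. The function
$$(f_1K_0-1)(f_1-1)=(w_0-1)(w_1-1)$$
agrees, which yields $(\kappa-1)(K_0-\kappa^{-1})=0$. So $K_0=\kappa^{-1}$ and $K_0'=\kappa$. By Lemma 4.1(3), $K_0$ is a constant on $\mathcal R_0$. Hence $\omega^{\pm1}=K_0K_0'=1$, a contradiction.

*The case $r=2$.* With $\varpi=x_0/x_4=\omega^{\pm1}$, both points satisfy
$$(f_0-1)(f_2-1)=\varpi(f_1-1)(f_3-1).\tag{4.2}$$
Along $X_0$, the coefficient of $c$ in $f_2$ is $-\varpi(w_3-1)/f_0^2$. Comparing it at $\rho$ and $\rho'$ gives $\kappa^3=1$. Subtract $\kappa$ times (4.2) at $\rho$ from (4.2) at $\rho'$, and divide by $\kappa-1$. We obtain
$$f_0f_2+\varpi(f_1+f_3)=(1-\varpi)\kappa^{-1}.$$
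This holds on an open subset of $\mathcal R_0$, hence everywhere. Exchanging $\rho$ and $\rho'$ shows that the same function equals $(1-\varpi)\kappa$. So $\kappa^2=1$, and $\kappa=1$, a contradiction.

Thus all the $f_j^k$ agree. By (S) and Lemma 4.1(1), some $w_j^{k'}$ agrees for each neighbour $k'$ of $k$. Repeating the argument, the $f_j^k$ agree for all $j$ and $k$.

Use $H$ to pass to the slice $\mathcal W_0$ on which the $x_2^k$ agree for all $k$. There all the $x_j^k$ agree. Call $|a-b|$ the height of an entry $(a,b)$. Since $f_{l-1}^{k+1}$ agrees along the move (4.1), the entries of height two agree for odd $l$, and by symmetry for even $l$.

A Stokes move changes the entries of height one by expressions in the entries of height at most two. So it preserves $\mathcal W_0$. Now (4.1) and induction on the height show that all the $S_j$ agree.

The other moves fix $S_2$, so they too preserve $\mathcal W_0$. By (1.6), the matrices $\beta_\pm$ agree.

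If $u_1$ is irregular, then $C_1V_+=\beta_-^{-1}V_+$ agrees, for all $k$ and in every sector. So the Stokes flags at $u_1$ agree, and hence so does $D_1$.

If $u_1$ is simple, then $M_1\mathbf e_1$ is proportional to $M_1'\mathbf e_1$. The Stokes moves conjugate $M_1$ and $M_1'$ simultaneously by all elements of $SL_m$ near $1$. So $M_1^{-1}M_1'$ fixes an open set of lines, and it is scalar.

The other poles follow by (C3). ∎

### 4.3. Proof of Theorem 0.2

Let $\mathcal Z\subset\mathcal P^N$ be the zero set of all relations of the given solutions. It is irreducible and invariant under the isomonodromy vector fields. By Theorem 0.1 it dominates the stable locus of each factor.

By (F1), near the given tuple, $\mathcal Z$ is the product of an open set of times and an analytic subset of $\mathcal R_0^N$. Let $\mathcal V$ be a local irreducible component of that subset through $(\rho^1,\dots,\rho^N)$. By Theorem 2.1, a neighbourhood of a general point of $\mathcal V$ gives an admissible manifold $\mathcal W$.

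Suppose that some $w_j^k$ takes equal values on two factors of $\mathcal W$. By Lemma 4.2, applied to the projection to these factors, they are equivalent on an open subset of $\mathcal V$. Among irreducible data, equivalence is a closed analytic condition, because $H/\mathbb C^*$ acts properly and the scalar factors are $m$-th roots of unity. So two of the given solutions are equivalent, contrary to the hypothesis.

Therefore (S) shows that every $X_j^k$, acting on any one factor, is tangent to $\mathcal W$. Proposition 3.4 gives $\dim\mathcal W=N(d+m-1)$. So the transcendence degree is $Nd$. ∎

## 5. Generic exponents

*Proof of Corollary 0.3.* Let $G$ be the Zariski closure of the group in the definition of fullness. A $G$-invariant subspace of dimension $k$ selects $k$ exponents at each pole. Taking determinants of (1.1) on it shows that their total is an integer. So $G$ is irreducible.

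Its identity component is then reductive and contains $H$, so it is a block diagonal group. It contains all the generators attached to the irregular poles. If there were several blocks, the monodromy at some simple pole would permute $l\ge2$ of them cyclically. It would then have two eigenvalues with ratio $e^{2\pi i/l}$, which is excluded. Thus every solution is full.

For the same reason, no root of unity other than $1$ preserves the spectrum of the monodromy at a simple pole. So equivalent solutions agree modulo $H$, and the first statement follows from Theorem 0.2.

For the second statement, let $\mathbb K$ be an algebraically closed differential extension of $\mathbb C(\mathbb B)$. Suppose that a solution has a Zariski closure $V$ over $\mathbb K$ with $0<\dim V<d$. Then $V$ satisfies a non-trivial equation $\sum_{a=1}^N\kappa_a\phi_a=0$, where $\kappa_a\in\mathbb K$ and the $\phi_a$ are regular functions on $\mathcal P/H$ that are linearly independent over $\mathbb C(\mathbb B)$.

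The function field of $V^N$ contains $N$ distinct solutions $A^1,\dots,A^N$, and $\det(\phi_a(A^b))=0$. Their Zariski closure over $\mathbb C$ is therefore a proper invariant subvariety of the fibre power $(\mathcal P/H)^N$. It is irreducible and lies in no diagonal, so it contains a tuple of $N$ distinct analytic solutions. This contradicts the first statement. ∎

**Example 5.1.** For $m=2$, the theorems apply to the unramified degenerate Garnier systems with a pole of order at least three, including Painlevé II and IV. For $n=0$ the system (0.1) is polynomial and $d=(m-1)(mr-m-2)$. In this case the exponents are generic as soon as no difference $\theta_a-\theta_b$, and no sum over a non-empty proper subset of the $\theta_a$, is an integer.
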